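# Uniqueness and stability of the smallest nontrivial blocking sets in PG(2,p)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blokhuis proved in 1994 that a blocking set of PG(2,p) containing no line has at least 3(p+1)/2 points. We prove that for every prime p ≥ 59 the projective triangle is the only example of this size. Moreover, every other nontrivial minimal blocking set is larger by at least cp, for an absolute constant c > 0. As an application, we classify the minimal dominating sets of PG(2,p) up to size (5/2+c)p.

## 1. Introduction

A *blocking set* in a projective plane is a set of points meeting every line. It is *nontrivial* if it contains no line. For an odd prime $p$, a *projective triangle* is a set projectively equivalent to
$$\Delta=\{(0,1,-s),\ (-s,0,1),\ (1,-s,0)\ :\ s\in\mathbb F_p \text{ is a square or } 0\}.$$
It is a nontrivial blocking set of PG(2,p) of size $3(p+1)/2$.

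**Previous results.**

- Blokhuis [1] proved that every nontrivial blocking set of PG(2,p) has at least $3(p+1)/2$ points.
- Blokhuis, Brouwer and Wilbrink [2] classified the examples of this size for $p<41$. Examples other than $\Delta$ occur only for $p=7$ and $p=13$.
- More is known for sets of *Rédei type*, which have all but $p$ of their points on a line. Lovász and Schrijver [11] showed that a nontrivial one of size $3(p+1)/2$ is a projective triangle. Gács [5] showed that the other nontrivial minimal ones have at least $5p/3-O(1)$ points.

Without the Rédei hypothesis, to my knowledge, uniqueness was open for every $p\ge41$, and no gap above $3(p+1)/2$ was known for large $p$. Sziklai's recent work on the linearity conjecture [13] concerns sizes strictly below $3(q+1)/2$ in PG(2,q). For prime $q$, that range contains only trivial blocking sets.

**Theorem 1.** *There is an absolute constant $c>0$ such that, for every prime $p\ge59$, every blocking set of PG(2,p) with at most $\frac32(p+1)+cp$ points contains a line or a projective triangle.*

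The linear order of the gap is best possible: for $p\equiv1\pmod 3$, Megyesi's construction gives minimal blocking sets of size $(5p+4)/3$ (see [7]). We do not compute $c$. Together with [2], Theorem 1 settles the case of equality in Blokhuis's theorem for all primes except $41,43,47,53$, which remain open.

Héger and Nagy [8] studied dominating sets of the incidence graph of a projective plane and related the small ones to blocking sets. Theorem 1 gives an explicit list.

**Corollary 2.** *Let $p\ge59$ be prime, and take $c\le1/10$ in Theorem 1. Up to duality, every minimal dominating set of PG(2,p) of size at most $\frac12(5p+3)+cp$ consists of either*

1. *the points of a line $\ell$ and the lines through a point $P\in\ell$, with $P$ and $\ell$ removed; or*
2. *all lines through a point $P$ and the points of $T\setminus\{P\}$, where $T$ is a projective triangle or a line missing $P$.*

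**Method.** Section 2 extends Blokhuis's polynomial argument by one order in a second variable. This shows that the centroids of the secants through any point of the blocking set lie on a curve of small degree. In the case of equality the curve is a line, and Section 3 exploits the resulting linear algebra. Sections 4–6 treat near-equality by interpolation.

## 2. The centroid lemma

In Sections 2–6, $B$ is a minimal nontrivial blocking set of PG(2,p), with
$$n=|B|=p+1+d,\qquad d\le p-2,\qquad e=2d-p-1=2n-3(p+1).$$
For a line $L$ put $m_L=|L\cap B|$. We call $L$ a *tangent* if $m_L=1$ and a *secant* if $m_L\ge2$. Sums over $L$ run over secants, and $t_2$ is the number of 2-secants. Considering the lines through a point of $L\setminus B$ gives $m_L\le d+1$.

By minimality, each $b\in B$ lies on a tangent. A *chart at $b$* is a system of affine coordinates $(x,y)$ in which such a tangent is the line at infinity and $b$ is the vertical direction. For a secant $x=a$, let $r_a=m_L-1$ be the number of its affine points in $B$, and let $s_a$ be the sum of their $y$-coordinates.

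**Lemma 3.** *We have $e\ge0$, and every $b\in B$ lies on at least $d+1-e$ and at most $d+1$ secants. In a chart at $b$ there are polynomials $R\ne0$ and $W$, with $\deg R\le e$ and $\deg W\le e+1$, such that*
$$R(a)\,s_a=r_a\,W(a)\quad\text{for every secant }x=a.\tag{1}$$

*Proof.* Let $(x_i,y_i)$ be the affine points of $B$. Since $B$ is blocking, the form $F=Y\prod_i(X-x_iZ-y_iY)$ vanishes on $\mathbb F_p^3$. Dividing by $X^p-X$, $Y^p-Y$, $Z^p-Z$ and taking terms of top degree gives
$$F=X^pF_1+Y^pF_2+Z^pF_3,$$
with forms $F_i$ of degree $d+1<p$. Setting $Y=0$ shows that $Y$ divides $F_1$ and $F_3$. Hence $\prod_i(X-x_i-y_iY)\equiv f+f_1Y\pmod{Y^2}$, where
$$f=X^ph+l,\qquad f_1=X^ph_1+l_1,\qquad \deg h,\deg l\le d,\qquad \deg h_1,\deg l_1\le d-1.$$
On the other hand,
$$f=\prod_a(X-a)^{r_a},\qquad f_1=-f\sum_a\frac{s_a}{X-a}.$$
In particular, $h$ is monic of degree $d$. The polynomial $g=\prod_a(X-a)$ divides $Xh+l$, so $\deg g\le d+1$. Define
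$$R=\frac gf(f'h-fh')=\frac gf(l'h-lh'),\qquad W=\frac gf(fh_1-f_1h)=\frac gf(lh_1-l_1h).$$
The first expressions show that $R,W$ are polynomials with $R(a)=r_ag'(a)h(a)$ and $W(a)=s_ag'(a)h(a)$. This gives (1). The second expressions give
$$\deg R\le\deg g-(d+1-e)\le e,\qquad \deg W\le e+1.$$

If $R=0$, then $l/h$ has zero derivative and degree less than $p$, so it is constant. Then $f$ has a root of multiplicity at least $p$, and $B$ contains a line. Thus $R\ne0$, which gives $e\ge0$ and $\deg g\ge d+1-e$. ∎

Counting incidences with all lines gives $\sum_L(m_L-1)=pd+p+d$. By Lemma 3, $\sum_Lm_L$ lies between $n(d+1-e)$ and $n(d+1)$. Consequently
$$\#\{\text{secants}\}=d^2+O((e+1)p),\qquad \sum_L(m_L-3)=-3+O(ep).\tag{2}$$
In particular, the last sum is exactly $-3$ when $e=0$.

## 3. The case of equality

**Theorem 4.** *If $p\ge59$ and $e=0$, then $B$ is a projective triangle.*

Here $p=2d-1$, $n=3d$ and $d\ge30$. If some secant has $d+1$ points, then $B$ is of Rédei type and [11] applies. So **assume that $m_L\le d$ for all $L$**. We derive a contradiction.

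Every $b\in B$ lies on exactly $d+1$ secants, so
$$\sum_{L\ni b}(m_L-2)=2d-2=p-1.\tag{3}$$

### 3.1. Axes and poles

Now $R$ is a nonzero constant and $W$ has degree at most 1. Call the line $y=W(x)/R$ the *axis* $v_b$ of $b$. It does not pass through $b$. We may choose the chart so that $v_b$ is $y=0$, and then all $s_a$ vanish. In particular, if $bb'$ is a 2-secant, then $b'\in v_b$.

Represent points by vectors and lines by two-dimensional subspaces of $\mathbb F_p^3$. Let $\lambda_b$ be the linear form with kernel $v_b$ and $\lambda_b(b)=1$. For $S\subseteq B$ define
$$\Pi_S(z)=\sum_{b\in S}\lambda_b(z)\,b.$$
This operator has trace $|S|$. Write $\Pi_L=\Pi_{L\cap B}$. These operators are finite-field analogues of the Dunkl systems of [4].

Let $L$ be a secant, with a determinant form $[\ ,\ ]$. For $b\in L\cap B$, the condition $s_a=0$ says that
$$\lambda_b(z)=\frac1{m_L-1}\sum_{b'\in L\cap B,\ b'\ne b}\frac{[b',z]}{[b',b]}\qquad(z\in L).$$
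Cramer's rule gives $\frac{[b',z]}{[b',b]}b+\frac{[b,z]}{[b,b']}b'=z$. Summing over unordered pairs shows that $\Pi_L$ acts on $L$ as the scalar $m_L/2$.

Let $\ell$ be a linear form with kernel $L$. Define the *pole* of $L$ to be the point
$$O_L=\sum_{b'\in B\setminus L}\frac{b'}{\ell(b')}.$$
We have $\ell(O_L)=3d-m_L\not\equiv0\pmod p$, so $O_L\notin L$. If $b\in L\cap B$ and $L$ is $x=a$ in the chart at $b$, then $\lambda_b(O_L)$ is proportional to $\sum_{a'\ne a}s_{a'}/(a'-a)=0$. So the axes of all points of $L\cap B$ pass through $O_L$.

Thus $\Pi_L$ is $m_L/2$ times the projection onto $L$ along $O_L$. In particular,
$$\Pi_Lb=\tfrac12m_L\,b,\qquad \lambda_b\Pi_L=\tfrac12m_L\,\lambda_b\qquad(b\in L\cap B).\tag{4}$$
Summing over the secants through $b$ and using (3) gives $\Pi_Bb=db$. Hence $\Pi_B=d\cdot\mathrm{Id}$.

### 3.2. The axes are distinct

**Lemma 5.** *The map $b\mapsto v_b$ is injective.*

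*Proof.* Call its fibres *classes*. For a class $S$ write $s=|S|$ and $s_L=|S\cap L|$, and similarly for a class $S'$. Since $\Pi_L$ has rank two, $s_L\le m_L-1$. By (3), this implies $s\le p$.

For a point $O$, let $T_O=\{b\in B:O\in v_b\}$, and let $\mathcal L_O$ be the set of secants with pole $O$. Every $L\in\mathcal L_O$ has $L\cap B\subseteq T_O$. Conversely, a secant joining points from different classes of $T_O$ belongs to $\mathcal L_O$.

*Step 1: a collinear class is a single point.*

Suppose that a class $S$ with axis $v$ and $s\ge2$ lies on a line $L_0$. Put $O_0=v\cap L_0$. The sets $T_O\setminus S$, for $O\in v$, partition $B\setminus S$. Write $P_O=\Pi_{T_O\setminus S}$.

For $b\in S$, compute $P_Ob$ by summing over the secants $L\in\mathcal L_O$ through $b$. A secant $L\ne L_0$ contributes $\frac12(m_L-2)b$, and $L_0$ can only contribute a vector in $L_0$. So $P_O$ preserves $L_0$. If $O\ne O_0$, then $P_O$ also kills $O\notin L_0$, so its image lies in $L_0$. Since $\Pi_B=d\cdot\mathrm{Id}$, the operator $P_{O_0}$ acts as $d$ on $\mathbb F_p^3/L_0$.

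The point $O_0$ is not the pole of $L_0$. Hence every $b\in S$ is an eigenvector of $P_{O_0}$, with eigenvalue
$$\tfrac12\sum_{b\in L\in\mathcal L_{O_0}}(m_L-2).$$
The point $O_0$ is a third eigendirection in $L_0$, with eigenvalue zero. So $P_{O_0}$ vanishes on $L_0$. By (3), all secants in the displayed sum are 2-secants. Their number is $|T_{O_0}\setminus S|\equiv\operatorname{tr}P_{O_0}=d\pmod p$. Thus $b$ lies on only one other secant, contradicting (3) and $m_L\le d$.

*Step 2: suppose that $T_O$ contains at least three classes.*

For $b$ in a class $S\subseteq T_O$, equation (4) gives
$$\lambda_b\Pi_{T_O}=\Big(s+\sum_{b\in L\in\mathcal L_O}(\tfrac12m_L-s_L)\Big)\lambda_b=\tfrac12\Big(|T_O|+s-\sum_{b\in L\in\mathcal L_O}s_L\Big)\lambda_b.$$
The transpose of $\Pi_{T_O}$ has image in the two-dimensional space of forms vanishing at $O$, and it has three eigendirections there. It is therefore scalar on that space, and taking the trace shows that the scalar is $|T_O|/2$. Thus
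$$\sum_{b\in L\in\mathcal L_O}s_L=s\tag{5}$$
modulo $p$. The left side lies between $1$ and $s+d$, and $s\le p$, so (5) holds in the integers.

Summing (5) over $b\in S$ gives $\sum_{\mathcal L_O}s_L^2=s^2$. For distinct classes $S,S'\subseteq T_O$, counting pairs gives $\sum_{\mathcal L_O}s_Ls'_L=ss'$. Hence $\sum_{\mathcal L_O}(s_L/s-s'_L/s')^2=0$. So every secant in $\mathcal L_O$ meets every class of $T_O$, and has $m_L\ge3$.

*Step 3: suppose that $T_O$ consists of two classes $S,S'$, with axes $v,v'$.*

Let $L\in\mathcal L_O$. On $L$, the operators $\Pi_{S\cap L}$ and $\Pi_{S'\cap L}$ have rank at most one and sum to $m_L/2$. Taking the determinant of the second gives $\frac12m_L(\frac12m_L-s_L)=0$ in $\mathbb F_p$. Therefore $s_L=s'_L$.

If all members of $\mathcal L_O$ are 2-secants, then $S\subseteq v'$ and $S'\subseteq v$. By Step 1, both classes are then single points.

Otherwise, we claim that $\sum_{\mathcal L_O}(m_L-3)\ge0$. Put $\sigma=|S\cap v'|$ and $\sigma'=|S'\cap v|$. Neither $v$ nor $v'$ belongs to $\mathcal L_O$, since both contain $O$. As some secant in $\mathcal L_O$ has $s_L\ge2$, there is a point of $S$ off $v'$. The secants joining it to $S'\cap v$ are distinct and are not 2-secants, so each contains a point of $S'\setminus v$. Thus $s'\ge2\sigma'$, and likewise $s\ge2\sigma$.

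For $L\in\mathcal L_O$, let $i,i'\in\{0,1\}$ count its points in $S\cap v'$ and $S'\cap v$. Then
$$2(m_L-3)=4s_L-6\ \ge\ s_L(i+i')-4ii'.$$
This is immediate if $s_L\ge2$. If $s_L=1$, then $i=i'=1$ and equality holds. The right side sums to $s\sigma'+s'\sigma-4\sigma\sigma'\ge0$, proving the claim.

*Step 4: conclusion.*

Since $\sum_L(m_L-3)=-3$, Steps 2 and 3 show that some class is a single point $b$. Let $S'$ be any other class, and let $O$ be the intersection of the two axes.

If $T_O$ has two classes, then $s_L=s'_L=1$ for all $L\in\mathcal L_O$, so $S'$ is a single point by Step 3. Otherwise, (5) shows that only one secant of $\mathcal L_O$ passes through $b$. That secant contains $S'$, and Step 1 applies. ∎

**Lemma 6.** *Some point of $B$ lies on at most 11 secants with $m_L\ne3$.*

*Proof.* Call a secant *long* if $m_L\ge4$. Let $E_1$ be the sum of $m_L-3$ over the long secants that are axes, and $E_0$ the sum over the other long secants. By (2), $t_2=E_0+E_1+3$. By Lemma 5,
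$$2t_2\le\sum_{b\in B}|B\cap v_b|\le3n+E_1.$$
Hence $E_1+2E_0\le3n-6$. There are at most $n+E_0$ long secants, so
$$\sum_{m_L\ne3}m_L\le2t_2+E_0+E_1+3(n+E_0)=3(E_1+2E_0)+3n+6<12n.\qquad∎$$

### 3.3. Proof of Theorem 4

Take the point $b$ from Lemma 6 and use the notation of the proof of Lemma 3. Call a root of $g$ *ordinary* if it corresponds to a 3-secant, and *exceptional* otherwise. There are at most 11 exceptional roots and at least $d+1-11\ge20$ ordinary ones.

Since $\deg g=d+1$, we have $g=Xh+l$ and $f=(X^p-X)h+g$. The two expressions for the constant $R$ give
$$R=gh\,f'/f-gh',\qquad Rf/g=g'h-gh'-h^2.$$
Subtracting and multiplying by $g/h$, we obtain
$$(g^2)'+\Omega g^2=-R\,(X^p-X),\qquad\text{where }\ \Omega=\frac{f'}f+\frac hg-3\frac{g'}g.\tag{6}$$

The function $\Omega$ has at most simple poles, all at roots of $g$. If a root $a$ corresponds to an $m$-secant with $m\ge3$, then $0=f'(a)=g'(a)-h(a)$, so the residue at $a$ is $m-3$. In particular, $\Omega$ is regular at the ordinary roots.

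Put
$$V=\frac{3g''+\Omega g'}g,\qquad A=12V+15\Omega'-2\Omega^2.$$
Differentiating (6) twice and dividing by $g$ gives
$$2Vg'+2g'''+2\Omega g''+4\Omega'g'+\Omega''g=0.\tag{7}$$
Hence $V$ is regular at every ordinary root. At such a root, the definition of $V$ gives
$$3g''=-\Omega g',\qquad 3g'''=(V-\Omega'+\Omega^2/3)\,g'.$$
Substituting in (7) gives $\frac29Ag'=0$. So $A$ vanishes at all ordinary roots.

At infinity, $\Omega=-3X^{-1}+O(X^{-2})$. Since $\deg g\equiv3/2\pmod p$, we get $V=-\frac94X^{-2}+O(X^{-3})$. The coefficient of $X^{-2}$ in $A$ is therefore $-27+45-18=0$, and $A=O(X^{-3})$.

The poles of $A$ are at most double and lie at exceptional roots. Its numerator thus has degree at most $22-3=19$, and it has at least 20 zeros. So $A=0$.

By (3), some secant through $b$ has $4\le m\le d$. At the corresponding root $a$, the coefficient of $(X-a)^{-2}$ in $A$ is $-(m-3)(2m-3)$. This is nonzero modulo $p=2d-1$, a contradiction. ∎

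## 4. Incidence lemmas

In Sections 4–6 we consider a sequence of primes $p\to\infty$ and sequences of objects indexed along it. We fix a nonprincipal ultrafilter on the indices and take all limits and asymptotic statements along it. Thus every bounded real sequence has a limit. Curves are taken over $\overline{\mathbb F}_p$.

Call $U\subseteq\mathrm{PG}(2,p)$ *diffuse* if $|U|\le2p$ and every sequence of curves of bounded degree contains $o(p)$ points of $U$. Throughout this section, $U$ is diffuse.

We use degree reduction by random sampling, as in Guth and Katz [6]. The derivation and resultant argument is close to those in the recent finite-field Szemerédi–Trotter theorems [10, 12].

Choose affine coordinates over $\overline{\mathbb F}_p$ in which all points $b=(x_b,y_b)$ of PG(2,p) are affine and have distinct $x$-coordinates. For a polynomial $\Phi(x,t,s)$ put
$$\Phi_b(t)=\Phi(x_b,\,t,\,y_b-tx_b).$$
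Say that $\Phi$ *contains* $b$ if $\Phi_b$ is the zero polynomial.

**Lemma 7.** *Fix $\gamma>0$, $0<\eta<1/10$ and an integer $k\ge1$, and put $N=\lceil8\eta p/k\rceil$. Suppose we are given $O(p)$ subsets of $U$, each of size at least $\gamma p$. Then there is a polynomial $\Phi$, of degree at most $k$ in $x$ and total degree at most $N$ in $(t,s)$, which contains at least $\gamma\eta p/2$ points of each subset and at most $25\eta p$ points of $U$.*

*Proof.* Sample the points of $U$ independently with probability $\eta$. By the Markov and Chernoff bounds, some sample has at most $4\eta p$ points and meets each given subset in at least $\gamma\eta p/2$ points. Containing a point imposes at most $N+1$ linear conditions, and $(k+1)\binom{N+2}2>4\eta p(N+1)$. So some $\Phi\ne0$ contains the sample.

A point contained in $\Phi$ is contained in an irreducible factor $\Psi$. Let $N_\Psi$ be the degree of $\Psi$ in $(t,s)$. Put $\partial=\partial_t-x\partial_s$, so that $(\partial\Psi)_b=\Psi_b'$.

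Suppose $\partial\Psi=0$. Since $N<p$, we have $\Psi=G(x,s+tx)$ for a polynomial $G$, and $\deg G=\deg_x\Psi$. The points contained in factors of this kind therefore lie on a curve of degree at most $k$. Only $o(p)$ of them belong to $U$.

Suppose $\partial\Psi\ne0$. It has smaller degree in $(t,s)$, so it is coprime to $\Psi$. Their resultant in $x$ is a nonzero polynomial in $(t,s)$ of degree at most $(2k+1)N_\Psi$. (If $\Psi$ does not involve $x$, use $\Psi$ itself.) It vanishes on the line $s=y_b-tx_b$ for each $b$ contained in $\Psi$. Factors of this kind thus contain at most $(2k+1)N\le24\eta p+O(1)$ points in total. ∎

**Lemma 8.** *If $M\to\infty$, only $o(p^2)$ pairs of points of $U$ lie on lines with more than $M$ points of $U$.*

*Proof.* Call such lines rich. If the claim fails, then for some fixed $\gamma>0$ at least $\gamma p$ points $b\in U$ are each joined by rich lines to at least $\gamma p$ points of $U$. Apply Lemma 7 to these neighbourhoods, with $k>16/\gamma$ and $\eta<\gamma/25$.

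Suppose $\Phi$ contains $j$ points of the line $y=t_0x+s_0$. Write
$$\Phi(x,t_0+z,s_0-zx)=\sum_i\phi_i(x)z^i.$$
Each $\phi_i$ has degree at most $k+i$ and has $j$ roots. So for every $b$ on this line, $\Phi_b$ vanishes at $t_0$ to order at least $j-k$.

Each point lies on $O(p/M)=o(p)$ rich lines. For each of our points $b$, the polynomial $\Phi_b$ therefore has at least $\gamma\eta p/2-o(p)>N$ zeros, counted with multiplicity. Thus $\Phi$ contains at least $\gamma p>25\eta p$ points of $U$, a contradiction. ∎

**Lemma 9.** *Fix $K$, and let $E=o(p)$. Suppose we are given at most $Kp$ pairs $(b,\Gamma)$, where $b\in\mathrm{PG}(2,p)$ and $\Gamma$ is an irreducible curve of degree at most $E$ whose projection from $b$ is nonconstant of degree at most $K$. Then the total number of lines $bb'$ with $b'\in(U\cap\Gamma)\setminus\{b\}$ is $o(p^2)$.*

*Proof.* Fix small $\gamma,\eta>0$. Pairs with $|U\cap\Gamma|<\gamma p$ contribute at most $K\gamma p^2$ lines. Apply Lemma 7 to the remaining sets $U\cap\Gamma$, with $k>16K/\gamma$.

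On the normalization of such a curve $\Gamma$, the function $x$ has degree at most $E$, and the slope $t=(y-y_b)/(x-x_b)$ has degree at most $K$. So $\Phi(x,t,y_b-tx_b)$ has at most $kE+KN$ poles. It has at least $\gamma\eta p/2-1>kE+KN$ zeros, so it vanishes identically.

Hence, for every $b'\in(U\cap\Gamma)\setminus\{b\}$, the slope of $bb'$ is a root of $\Phi_{b'}$. A point $b'$ not contained in $\Phi$ accounts for at most $N$ such lines. The total is at most
$$K\gamma p^2+25\eta p(p+1)+2pN.$$
Since $\gamma$ and $\eta$ were arbitrary, this proves the lemma. ∎

## 5. Near-extremal sets lie on curves

Suppose Theorem 1 is false. Passing to minimal blocking subsets, we obtain a sequence of sets $B$, none a projective triangle, with $p\ge59$ and $e/p\to0$. Theorem 4 gives $e\ge1$, so $p\to\infty$. Every point of $B$ lies on $(1+o(1))d$ secants, and $d\sim p/2$. By (2),
$$\tau:=\lim\frac{t_2}{d^2}=\lim\frac1{d^2}\sum_{m_L\ge4}(m_L-3).\tag{8}$$

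The *mass* of a sequence of sets $S$ is $\mu(S)=\lim|S\cap B|/d$. Thus $\mu(B)=3$. A *heavy curve* is a sequence of irreducible curves of fixed degree and positive mass. We identify sequences that agree along the ultrafilter.

By Bézout's theorem, two distinct heavy curves share $O(1)$ points. So the heavy curves form a finite or countable list $C_1,C_2,\dots$, of total mass $\beta\le3$. Put
$$B_j=B\cap(C_1\cup\dots\cup C_j),\qquad \varepsilon_j=\beta-\mu(B_j),$$
so that $\varepsilon_j\to0$. (If the list is finite, $B_j$ is eventually constant.) Letting $j$ tend to infinity sufficiently slowly along the sequence gives a set $B_*$ of mass $\beta$ which contains each fixed $B_j$. The set $U=B\setminus B_*$ misses every heavy curve, so it is diffuse.

Fix a chart at each $b\in B$. Let $C$ be a heavy curve other than a line through $b$. Its equation factors as
$$q_C(x)\prod_i(y-y_{C,i}),$$
where $q_C$ is a polynomial and the $y_{C,i}$ are conjugate algebraic functions over $\overline{\mathbb F}_p(x)$. Call these functions the *branches of $C$ seen from $b$*. Their number is $\deg C$ minus the multiplicity of $C$ at $b$. A line through $b$ has no branches.

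**Lemma 10.** *Only $o(p^2)$ secants contain exactly one or two points of $U$.*

*Proof.* Fix $j$. Discard the secants that meet $B_*\setminus B_j$ or equal one of $C_1,\dots,C_j$. There are at most $(\varepsilon_j+o(1))d^2$ of them.

For $b\in B$, let $y_1,\dots,y_J$ be all branches of $C_1,\dots,C_j$ seen from $b$. Let $q$ be the product of the corresponding polynomials $q_C$. With $R,W$ from Lemma 3, put
$$P_b(x,y)=q^{2^J}\prod_{I\subseteq\{1,\dots,J\}}\Big(R\cdot\Big(y+\sum_{i\in I}y_i\Big)-(|I|+1)W\Big).$$
The product is symmetric in the $y_i$, and the power of $q$ clears its denominators. So $P_b$ is a polynomial, of degree $2^J$ in $y$ and total degree $O_j(e+1)=o(p)$.

Let $L$ be a remaining secant with one or two points of $U$. Choose distinct $b'\in L\cap U$ and $b\in L\cap B$ so that all other points of $L\cap B$ lie in $B_j$. Write $L$ as $x=a$ in the chart at $b$.

The condition $q(a)R(a)=0$ holds for only $o(p^2)$ pairs $(b,L)$. In all other cases, $P_b(a,y)$ is not the zero polynomial, and (1) shows that it vanishes at $b'$. So $b'$ lies on a nonvertical component of $P_b=0$. Lemma 9 bounds the number of these secants by $o(p^2)$. Finally let $j\to\infty$. ∎

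**Proposition 11.** *We have $\beta=3$.*

*Proof.* Suppose first that $\beta=0$, so $U=B$. Lemma 10 gives $\tau=0$. By (8), only $o(p^2)$ secants are not 3-secants. If $M\to\infty$ slowly enough, (2) shows that the secants with at most $M$ points carry $(6+o(1))d^2$ ordered pairs. There are $(9+o(1))d^2$ ordered pairs in all, contradicting Lemma 8.

Now suppose $0<\beta<3$. For a secant $L$ put $u=|L\cap U|$ and $z=|L\cap B_*|$. Write
$$\langle\varphi\rangle=\lim d^{-2}\sum_{L:\,u\ge3}\varphi(L).$$
Since $\sum_Lm_L^2=O(p^2)$, Lemma 10 and Cauchy–Schwarz show that the secants with $u\in\{1,2\}$ have $\sum m_L=o(p^2)$. Counting incidences and pairs therefore gives
$$\langle u\rangle=3-\beta,\qquad\langle u(u-1)\rangle=(3-\beta)^2,\qquad\langle uz\rangle=\beta(3-\beta).$$
It follows that
$$0\le\langle(u-3)^2\rangle\le\langle u(u-3)\rangle=(3-\beta)(1-\beta),$$
so $\beta\le1$.

Put $\xi=\langle z\rangle$. Equation (8) gives $\xi\le\tau$. All but $o(p^2)$ of the 2-secants have both points in $B_*$, so counting incidences with $B_*$ gives $\xi+2\tau\le\beta$. Hence $\xi\le\beta/3$.

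The secants with $u=0$ have $z\ge2$ and carry $(\beta-\xi+o(1))d^2$ incidences. They carry at least as many ordered pairs of points of $B_*$. Therefore
$$0\le\langle z(z-1)\rangle\le\beta^2-\beta+\xi.$$
This gives $\beta\ge2/3$ and $\langle z^2\rangle\le\beta^2-\beta/3$. We also have $\langle z(u-3)\rangle\ge\beta(2-\beta)$. Combining these estimates,
$$0\le\langle(z-u+3)^2\rangle\le4\beta^2-\tfrac{25}3\beta+3.$$
The right side is convex and is negative at both $2/3$ and $1$, a contradiction. ∎

## 6. The curves form a triangle

### 6.1. Patterns

Let $C$ be a heavy curve, and let $S\subseteq B\cap C$ have positive mass. A *flag at $S$* is a pair $(b,L)$, where $b\in S$ and $L$ is a secant through $b$.

Fix a large $j$. By Proposition 11, all but $(\varepsilon_j\deg C+o(1))d^2$ flags at $S$ have the following property: $L$ is none of $C_1,\dots,C_j$, and each point of $L\cap B$ lies on exactly one of these curves. The *pattern* of such a flag is the vector $\mathbf k=(k_D)$, where $k_D$ counts the points of $(L\cap B)\setminus\{b\}$ on $D\in\{C_1,\dots,C_j\}$. Thus $k_D\le\deg D$ and $|\mathbf k|:=\sum_Dk_D=m_L-1$.

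Take limiting frequencies and then let $j\to\infty$. This gives a probability distribution on finitely supported patterns. Say that $\mathbf k$ *occurs at $S$* if it has positive probability, and *occurs at $C$* if it occurs at $B\cap C$. Counting pairs in $S\times(B\cap D)$ gives $\mathbb E\,k_D=\mu(D)$, except that $k_C=0$ when $C$ is a line. Hence
$$\mathbb E|\mathbf k|=\begin{cases}3-\mu(C)&\text{if $C$ is a line},\\ 3&\text{otherwise}.\end{cases}\tag{9}$$

In the chart at $b$, write $w_b=W/R$, and let $\bar y_D$ be the mean of the branches of $D$. Both are rational functions of $x$.

**Lemma 12.** *Suppose $\mathbf k$ occurs at $S$. Then for all $b$ in a subset of $S$ of positive mass, there is a set $I$ of branches seen from $b$, containing $k_D$ branches of each $D$, such that*
$$|\mathbf k|\,w_b=\sum_{i\in I}y_i=\sum_Dk_D\,\bar y_D.\tag{10}$$

*Proof.* There is a fixed $\gamma>0$ such that a positive mass of points $b\in S$ each belong to at least $\gamma p$ flags of pattern $\mathbf k$. For such $b$, consider
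$$\prod_I\Big(|\mathbf k|W-R\sum_{i\in I}y_i\Big),$$
where $I$ runs over all sets of the stated kind. The product is symmetric in the branches of each curve. After multiplication by bounded powers of the $q_D$, it is a polynomial in $x$ of degree $O(e+1)=o(p)$. By (1), it has at least $\gamma p-O(1)$ roots. So one factor vanishes, which is the first equality.

The second equality follows by averaging over the Galois group of the field generated by these branches. Its order is bounded, hence less than $p$. ∎

We use two standard facts. An irreducible curve of fixed degree at least two has $O(1)$ singular points and flexes when $p$ is large. Also, two fixed rational numbers that agree modulo $p$ along our sequence are equal.

**Lemma 13.** *Let $C$ be a heavy curve that is not a line, and let $\mathbf k$ occur at $C$.*

1. *We have $k_C/|\mathbf k|=\mu(C)/3$. In particular, $k_C\ge1$.*
2. *If $k_C=1$ and all other curves in the support of $\mathbf k$ are lines, then $C$ is a conic.*

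*Proof.* If $b\notin D$, then $\bar y_D$ is an affine-linear function of $x$. If $b$ is a smooth point of $C$ and not a flex, then $\bar y_C$ is not affine-linear. Indeed, with $r=\deg C$, the homogeneous equation of $C$ is
$$A_1(x,z)y^{r-1}+A_2(x,z)y^{r-2}+\cdots=0.$$
We have $\bar y_C=-A_2/((r-1)A_1)$ at $z=1$, and $b$ is a flex exactly when $A_1$ divides $A_2$.

Put $\rho=k_C/|\mathbf k|$. By (10), $w_b\equiv\rho\,\bar y_C$ modulo affine-linear functions, for all $b$ in a set $S\subseteq B\cap C$ of positive mass. Applying Lemma 12 again, every pattern $\mathbf k'$ occurring at $S$ satisfies $k'_C=\rho|\mathbf k'|$. Taking expectations at $S$ gives $\mu(C)=3\rho$. This proves part 1.

In the situation of part 2, equation (10) shows that a branch of $C$, seen from a smooth point of $C$, is rational. Its $\deg C-1$ branches are distinct and conjugate, so $\deg C=2$. ∎

Every point $O$ of PG(2,p) lies on at least $d+1-e$ lines meeting $B\setminus\{O\}$. For $O\in B$ this is Lemma 3, and for $O\notin B$ it holds because $B$ is blocking. Heavy lines are defined over $\mathbb F_p$, so
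$$\text{any family of concurrent heavy lines has total mass at most }2.\tag{11}$$

### 6.2. There are few 2-secants

**Proposition 14.** *We have $\tau=0$.*

*Proof.* Suppose a pattern with $|\mathbf k|=1$ occurs at a nonlinear heavy curve. By Lemma 13, that curve is a conic of mass 3. But an irreducible conic contains at most $p+1$ points of PG(2,p), so its mass is at most 2. Thus only 2-secants joining two distinct heavy lines contribute to $\tau$. Summing over unordered pairs of distinct heavy lines gives
$$\tau\le\sum_{\{\Lambda,\Lambda'\}}\mu(\Lambda)\mu(\Lambda').\tag{12}$$

Suppose $\tau>0$. Choose heavy lines $\Lambda\ne\Lambda'$ joined by a positive proportion of the 2-secants, and put $O=\Lambda\cap\Lambda'$.

*Claim: every heavy curve other than $\Lambda$ meets $\Lambda$ only at $O$.*

By Lemma 12, $w_b=\bar y_{\Lambda'}$ for all $b$ in a set $S\subseteq B\cap\Lambda$ of positive mass. Let $D_0\ne\Lambda$ be heavy. Since $\mathbb E\,k_{D_0}>0$, some pattern $\mathbf k$ with $k_{D_0}>0$ occurs at $S$. For a positive mass of $b\in S$, equation (10) gives $|\mathbf k|\bar y_{\Lambda'}=\sum_Dk_D\bar y_D$.

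Let $G_D$ be a form defining $D$. At $b=(0,1,0)\notin D$, the linear form $dG_D/(\deg D\cdot G_D)$ is the homogenization of $y-\bar y_D$. Therefore
$$|\mathbf k|\frac{dG_{\Lambda'}}{G_{\Lambda'}}=\sum_D\frac{k_D}{\deg D}\,\frac{dG_D}{G_D}$$
at unboundedly many points of $\Lambda$. The degrees are bounded, so this holds identically along $\Lambda$. Restricting to $\Lambda$ and taking the residue at a point $Q\ne O$ gives
$$\sum_D\frac{k_D}{\deg D}\,i_Q(D,\Lambda)=0\quad\text{in }\mathbb F_p,$$
where $i_Q$ denotes intersection multiplicity. The terms are nonnegative rationals with bounded numerators and denominators, and their number is bounded. So each term is zero, and $Q\notin D_0$. This proves the claim.

The same claim holds for $\Lambda'$. An irreducible conic cannot be tangent to both lines at $O$, so there is no heavy conic. All heavy lines pass through $O$. By (11) and Proposition 11, there is a heavy curve $C$ of degree at least 3. Its mass is less than 3, since heavy lines exist.

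By (9), a pattern $\mathbf k$ with $|\mathbf k|\le3$ occurs at $C$. Lemma 13 leaves two possibilities.

- If $k_C\ge2$, then $k_C=2$, $|\mathbf k|=3$ and $\mu(C)=2$.
- If $k_C=1$, then the support contains another nonlinear curve $D$. Viewing the same secants from $D$ shows that $k_D\ge2$. Hence $k_D=2$, $|\mathbf k|=3$ and $\mu(C)=\mu(D)=1$.

In either case, we have nonlinear curves of total mass 2 at which, by Lemma 13, every occurring pattern has size divisible by 3. So at least $(2-o(1))d^2$ incidences lie on secants with $m_L\ge4$. For these secants $m_L-3\ge m_L/4$, and (8) gives $\tau\ge1/2$.

The heavy lines have total mass at most 1, so (12) gives $\tau<1/2$. This is a contradiction. ∎

### 6.3. Proof of Theorem 1

By Proposition 14 and (8), all but $o(p^2)$ secants are 3-secants. So every occurring pattern has $|\mathbf k|=2$. By (9), every heavy curve is a line of mass 1. There are exactly three of them, and by (11) they form a triangle. By (2), $(1+o(1))d^2$ secants contain one point of $B$ from each side.

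Take this triangle as the coordinate triangle. Let $A_1,A_2,A_3\subseteq\mathbb F_p^*$ be the sets of parameters for which $(0,1,-s_1)$, $(-s_2,0,1)$ and $(1,-s_3,0)$, respectively, belong to $B$. These points are collinear exactly when $s_1s_2s_3=1$. Each $A_i$ has density $1/2+o(1)$. With normalized Fourier coefficients on $\mathbb F_p^*$, the count of collinear triples and Parseval's identity give
$$\sum_{\chi\ne1}\hat A_1(\chi)\hat A_2(\chi)\hat A_3(\chi)=\tfrac18+o(1),\qquad\sum_{\chi\ne1}|\hat A_i(\chi)|^2=\tfrac14+o(1).$$

By Cauchy–Schwarz, each $A_i$ has a nontrivial coefficient of modulus at least $1/2-o(1)$. The conjugate character has a coefficient of the same modulus, so Parseval's identity forces the character to be real. Hence each $A_i$ differs in $o(p)$ elements from a coset of the squares.

The count of collinear triples shows that the product of the three cosets is the group of squares. After a diagonal change of coordinates, we therefore have $|\Delta\setminus B|=o(p)$.

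Suppose $b\in B\setminus\Delta$. By Lemma 3, $b$ lies on at least $p-d$ tangents to $B$. Since $\Delta$ is blocking, each contains a different point of $\Delta\setminus B$. This is impossible, because $p-d\sim p/2$.

So $B\subseteq\Delta$. As $|B|\ge|\Delta|$, we get $B=\Delta$, contrary to the choice of the sequence. ∎

## 7. Proof of Corollary 2

Let $\mathcal D$ be a minimal dominating set of the stated size, with point set $\mathcal P$. Then $|\mathcal D|\le8p/3-2$. Héger and Nagy [8] prove that such a set contains, up to duality, $p$ lines through a point $P$. They also prove that it is of type 1 unless it contains all $p+1$ lines through $P$. Assume the latter. By minimality, $P\notin\mathcal P$.

Suppose $\mathcal D$ contains a line $\ell$ missing $P$. By minimality, $\ell$ misses $\mathcal P$. Add to $\mathcal P\cup\{P\}$ one point off $\ell$ from each other line of $\mathcal D$ missing $P$. The resulting set blocks the affine plane $\mathrm{PG}(2,p)\setminus\ell$ and has at most $|\mathcal D|-p-1<2p-1$ points. This contradicts the Jamison–Brouwer–Schrijver theorem [3, 9] that such a set has at least $2p-1$ points.

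So all lines of $\mathcal D$ pass through $P$, and $\mathcal P\cup\{P\}$ is a blocking set of size
$$|\mathcal D|-p\le\tfrac32(p+1)+cp.$$
By Theorem 1, it contains a line or a projective triangle $T$. Minimality gives $\mathcal P=T\setminus\{P\}$, and also excludes the case that $T$ is a line through $P$. ∎
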